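\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Kc}{K^{\mathrm{cont}}}
\newcommand{\Ks}{K^{\mathrm{sp}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Perf}{\mathrm{Perf}}
\DeclareMathOperator*{\colim}{colim}

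\title[Analytic cycles on open rigid spaces]{Analytic cycles and the logarithmic Hodge filtration of open rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the de Rham classes of analytic cycles on a smooth affine variety over a $p$-adic field: they are the classes which lie in the logarithmic Hodge filtration and are cycle classes on every affinoid. In good reduction this is the $p$-adic variational Hodge conjecture, with analytic cycles in place of algebraic ones. On a projective variety, the classes predicted by that conjecture come from analytic vector bundles outside a subset of codimension two. Both results follow from a comparison between continuous $K$-theory and logarithmic de Rham cohomology, valid for the complement of a strict simple normal crossing divisor in any smooth proper rigid space.
\end{abstract}

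\maketitle
\tableofcontents

\section{Introduction}

On a complex projective manifold, the Hodge filtration is expected to decide which rational cohomology classes come from subvarieties. On an affine manifold one may allow transcendental subvarieties. Then the Oka principle shows that the Hodge filtration imposes no condition at all.

\begin{theorem}[Grauert \cite{Gra}, Cornalba--Griffiths \cite{CG}]
Let $U$ be a smooth affine variety over $\mathbb{C}$ and $r\geq1$. Every class in $H^{2r}(U,\Q)$ is a rational multiple of the class of a closed analytic subvariety.
\end{theorem}

Let $k$ be a $p$-adic field with residue field $\kappa$. Over $k$, cycles on the special fibre take the place of the rational structure.

\begin{conjecture}[Fontaine--Messing]\label{FM}
Let $\cX$ be smooth and projective over $\cO_k$, with generic fibre $X$. A class $\alpha\in H^{2r}_{\dR}(X)$ comes from $\mathrm{CH}^r(X)_\Q$ if and only if it lies in $\Fil^r$ and is the crystalline class of an element of $\mathrm{CH}^r(\cX_\kappa)_\Q$.
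\end{conjecture}

Berthelot and Ogus \cite{BO} proved the case $r=1$. For any $r$, the work of Bloch--Esnault--Kerz \cite{BEK}, Beilinson \cite{Bei} and Antieau--Mathew--Morrow--Nikolaus \cite{AMMN} lifts a multiple of such a class to $\varprojlim_n K(\cX/p^n)$. Binda--Lundemo--Merici--Park \cite{BLMP2} recently extended this to semistable reduction. These theorems give classes on infinitesimal thickenings of the special fibre. They do not give bundles or subvarieties in characteristic zero.

Now let $X$ be a smooth proper rigid space over $k$ and $U=X\setminus D$ the complement of a strict simple normal crossing divisor. The logarithmic de Rham complex defines a filtration $\Fil^\bullet$ on $H^*_{\dR}(U)$. The comparison theorem of Li and Pan \cite{LP} (see also \cite{DLLZ}) recovers this filtered space from the \'etale cohomology of $U$. So, in contrast with complex geometry, the Hodge filtration is an analytic invariant. Our main theorem says that it governs analytic cycles. It applies to every smooth affine variety over $k$.

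\begin{theorem}\label{main}
Suppose that $U$ is Stein. For $r\ge1$ and $\alpha\in H^{2r}_{\dR}(U)$ the following are equivalent.
\begin{enumerate}
\item A positive integer multiple of $\alpha$ is the class of a closed analytic subspace of $U$ of pure codimension $r$.
\item A positive integer multiple of $\alpha$ is $\ch_r(E)$ for an analytic vector bundle $E$ on $U$.
\item \textup{(a)} $\alpha\in\Fil^r$, and \textup{(b)} $\alpha|_V\in\ch_r(K_0(V)_\Q)$ for every affinoid open $V\subset U$.
\end{enumerate}
If $U$ is affine with good reduction $U_\kappa$, then \textup{(3b)} holds if and only if $\alpha$ is the class of an element of $\mathrm{CH}^r(U_\kappa)_\Q$.
\end{theorem}

Thus the analogue of Conjecture \ref{FM} for analytic cycles on affine varieties is true in every codimension. For vector bundles one can go beyond Stein spaces.

\begin{theorem}\label{codim2}
Let $\cX$ be smooth and projective over $\cO_k$, and let $\xi\in K_0(\cX_\kappa)$ have crystalline Chern character in $\bigoplus_r\Fil^rH^{2r}_{\dR}(X)$. There is an integer $N>0$ with the following property. If $Y\subset X$ is a union of two affine open subschemes, there is an analytic vector bundle $E$ on $Y$ with
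\[
\ch_r(E)=N\,\ch_r^{\mathrm{crys}}(\xi)|_Y\qquad\text{for all }r\geq1.
\]
\end{theorem}

One can take for $Y$ the complement of a linear section of codimension two. We do not prove Conjecture \ref{FM} itself, because our bundles may have essential singularities along $X\setminus Y$. Remark \ref{left} describes what remains.

Both theorems rest on a comparison which needs no hypothesis on $U$ or on its reduction. Let $\Kc$ be the continuous $K$-theory of Morrow \cite{Mor16} and Kerz--Saito--Tamme \cite{KST}. In Section \ref{s2} we define a variant $\Ks$, which forgets the infinitesimal thickenings of the special fibre.

\begin{theorem}\label{comparison}
For any $U=X\setminus D$ as above there is a cartesian square of spectra
\[
\begin{tikzcd}
\Kc(U)_\Q\ar[r]\ar[d]&\Ks(U)\ar[d,"\ch"]\\
\bigoplus_{r\in\Z}R\Gamma(X,\Omega_X^{\geq r}(\log D))[2r]\ar[r]&\bigoplus_{r\in\Z}R\Gamma(X,\Omega_X^{\bullet}(\log D))[2r].
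\end{tikzcd}
\]
If $U$ is Stein, the Grothendieck group $K_0(U)$ of analytic vector bundles fits in an exact sequence
\[
\Ks_1(U)\to\bigoplus_r\frac{H^{2r-1}_{\dR}(U)}{\Fil^r}\to K_0(U)_\Q\to\Ks_0(U)\xrightarrow{\ch}\bigoplus_r\frac{H^{2r}_{\dR}(U)}{\Fil^r}.
\]
If $U$ is affine with good reduction, then $\Ks_0(U)=K_0(U_\kappa)_\Q$.
\end{theorem}

The left part of the sequence shows that essential singularities do occur.

\begin{corollary}\label{nonalg}
Let $k/\Q_p$ be finite, let $U$ be affine with good reduction, and suppose that $H^3(X,\cO_X)\neq0$. Then some analytic vector bundle on $U$ does not extend to a coherent sheaf on $X$. In particular it is not algebraic.
\end{corollary}

For $D=\varnothing$ and good reduction, the square in Theorem \ref{comparison} is essentially that of \cite{AMMN}, whose main theorem is our basic input. Logarithmic versions for topological cyclic homology, and for log structures along the special fibre, are in \cite{BLMP1,BLMP2}. Our boundary is horizontal, and the issue is that $U$ is not quasi-compact. Rationalizing on each affinoid only sees the stupid filtration of $\Omega^\bullet_U$, which gives no condition on $H^{2r}_{\dR}$ when $U$ is Stein. The logarithmic filtration appears when the denominators are required to stay bounded near $D$.

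We construct logarithmic $K$-theory as a colimit of $K$-theories of matrix orders along $D$. This lets us apply the theorem of \cite{AMMN} for associative rings, with no regular model, and it gives an explicit logarithmic Chern character. The idea of viewing a logarithmic theory as the cofibre of a transfer goes back to Hesselholt--Madsen \cite{HM}. The orders are the familiar ones describing parabolic bundles.

Section \ref{s2} collects what we need about continuous $K$-theory. In Section \ref{s3} we construct the logarithmic $K$-theory sheaves and show that they compute the $K$-theory of $U$. In Section \ref{s4} we compare them with logarithmic differential forms. In Section \ref{s5} we pass to vector bundles and cycles, and prove the results above.

\subsection*{Notations and Conventions}
The field $k$ is a complete discretely valued extension of $\Q_p$, with uniformizer $\varpi$ and perfect residue field $\kappa$. Rigid spaces are separated and viewed as adic spaces. A variety and its analytification are denoted by the same letter.

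The space $X$ is smooth, proper and connected of dimension $d$. We write $D=\bigcup_{i\in I}D_i$, where every intersection of the $D_i$ is smooth of the expected codimension. We identify $H^*(X,\Omega^\bullet_X(\log D))$ with $H^*_{\dR}(U)$ by \cite{Kie}, and $\Fil^r$ is the image of $H^*(X,\Omega^{\ge r}_X(\log D))$.

A space is \emph{Stein} if it is an increasing union of affinoid opens $S_n$ such that $\cO(S_{n+1})\to\cO(S_n)$ has dense image; these are the quasi-Stein spaces of \cite{KieB}. We say that $U$ is \emph{affine with good reduction} if $(X,D)$ is the generic fibre of a smooth projective $\cO_k$-scheme $\cX$ with a relative strict normal crossing divisor $\mathcal D$, and $\mathcal U=\cX\setminus\mathcal D$ is affine. Then $U_\kappa$ is the special fibre of $\mathcal U$, and $H^*_{\dR}(U)$ is its rigid cohomology \cite{BC}.

Rings are associative and unital, and $K$ is non-connective $K$-theory. A \emph{localizing invariant} takes exact sequences of small $\Z$-linear stable $\infty$-categories to fibre sequences. Banach algebras are over $\Q_p$. A \emph{lattice} in one is an open bounded subring.

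\section{Preliminaries}\label{s2}

\subsection{Continuous $K$-theory}
For a ring $R$ let $K^{(n)}(R)$ be the pushout of
\[
K(R[1/p])\longleftarrow K(R)\longrightarrow K(R\otimes^L_\Z\Z/p^n),
\]
and put
\[
\Kc(R)=\varprojlim_nK^{(n)}(R),\qquad \Ks(R)=\varprojlim_n\bigl(K^{(n)}(R)_\Q\bigr).
\]
The same formulas define localizing invariants. The relative $K$-groups of a nilpotent ideal in a $\Z/p^n$-algebra are $p$-groups of bounded exponent \cite[Theorem A]{GH11}. Hence $\Ks(R)=K^{(1)}(R)_\Q$ if $R$ is $p$-torsion free.

\begin{lemma}[{cf.\ \cite[Proposition 5.4]{KST}}]\label{lattice}
On rings with bounded $p$-power torsion, $\Kc$ and $\Ks$ invert $p$-adic completion. They also invert ring maps whose kernel and cokernel are killed by a power of $p$.
\end{lemma}

\begin{proof}
Completion changes neither $R\otimes^L\Z/p^n$ nor the category of $p$-power torsion perfect complexes. This proves the first assertion.

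The towers $K_*(R\otimes^L\Z/p^n)$ and $K_*(R/p^n)$ are pro-isomorphic \cite[\S2]{LT}. So for the second assertion it suffices to see that such a map $R'\to R$ induces a pro-isomorphism $K_*(R',p^nR')\to K_*(R,p^nR)$. We may assume that it is injective or surjective. For $c\gg0$ it then carries an ideal of $R'$ defining the $p$-adic topology isomorphically onto $J=p^cR$. The tower $R/p^n$ is pro-isomorphic to the tower of complexes $R\xrightarrow{p^n}R$. Thus $\mathrm{Tor}_i^R(R/J^n,R/J^n)$ is pro-zero for $i>0$, which is the criterion for pro-excision along $J$ (\cite{Mor18}, \cite[\S2]{LT}).
\end{proof}

For a Banach algebra $B$ and $F\in\{\Kc,\Ks\}$ we write $F(B)$ for the limit of $F(R)$ over the cofiltered set of lattices $R\subset B$. This is functorial for continuous homomorphisms, and any one lattice computes it.

\begin{proposition}[Morrow, Kerz--Saito--Tamme]\label{known}
The functor $\Kc$ satisfies descent for finite affinoid covers of affinoids. For an affinoid algebra $A$, the map $K_i(A)\to\Kc_i(A)$ is bijective for $i=0,1$.
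\end{proposition}

\begin{proof}
Descent is proved in \cite{Mor16}; see also \cite{Dah}. Let $R\subset A$ be a lattice. By \cite[5.5, 5.10]{KST}, the towers $K_0^{(n)}(R)$ and $K_1^{(n)}(R)$ are pro-isomorphic to $K_0(A)$ and $K_1(A)/(1+p^nR)$. Since $K_1(R,p^nR)=1+p^nR$ injects into $K_1(A)$, the map $K_2(A)\to K_2^{(n)}(R)$ is onto. So the relevant $\varprojlim^1$ terms vanish, and we conclude because $1+pR$ is complete.
\end{proof}

\subsection{The Beilinson square}
Let $B$ be a Banach algebra with lattice $R$. Let $C(B)$ be the mixed complex obtained from the Hochschild complex of $R$ by completing at $p$ and then inverting $p$. It does not depend on $R$. We write $HC_c(B)$, $HC^-_c(B)$ and $HP_c(B)$ for its cyclic, negative cyclic and periodic homology.

\begin{proposition}\label{beilinson}
There is a cartesian square, natural in $B$,
\[
\begin{tikzcd}
\Kc(B)_\Q\ar[r]\ar[d]&\Ks(B)\ar[d]\\
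HC^-_c(B)\ar[r]&HP_c(B),
\end{tikzcd}
\]
whose left arrow extends the Goodwillie--Jones trace on $K(B)$.
\end{proposition}

\begin{proof}
The $TC$ form of \cite[Theorem A]{AMMN}, valid for associative rings, is a natural cartesian square with top row $TC(R;\Q_p)\to TC(R/p;\Q_p)$ and bottom row $HC^-(R;\Q_p)\to HP(R;\Q_p)$. It is compatible with the Goodwillie--Jones trace on $K(R)$.

We have $TC(R;\Z_p)=\varprojlim TC(R/p^n;\Z_p)$ by \cite[\S3]{GH06}. The relative $K$-theory of $R/p^n\to R/p$ agrees with relative $TC(-;\Z_p)$ by \cite{DGM,GH11}. So the top row can be replaced by $(\varprojlim K(R/p^n))_\Q\to K(R/p)_\Q$. The bottom row maps to $HC_c^-(B)\to HP_c(B)$, and both have fibre $HC_c(B)[1]$. Finally, the trace $K(R)\to HC_c^-(B)$ factors naturally through $K(B)$. So we may push out the top row along $K(R)_\Q\to K(B)_\Q$, which does not change its fibre.
\end{proof}

Let $A$ be a smooth affinoid $k$-algebra. The map of mixed complexes
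\begin{equation}\label{hkr}
C(A)\to(\Omega^*_{A/k},0,d),\qquad a_0\otimes\dots\otimes a_n\mapsto\tfrac1{n!}\,a_0\,da_1\wedge\dots\wedge da_n
\end{equation}
is a quasi-isomorphism. This follows from the Hochschild--Kostant--Rosenberg filtration: as $\kappa$ is perfect, the $p$-completion of $L_{A^\circ/\Z}$ is pseudo-coherent over $A^\circ$ with generic fibre $\Omega^1_{A/k}$. We obtain a fibre sequence
\begin{equation}\label{fibre}
\bigoplus_r\Omega^{<r}_{A/k}[2r-1]\to\Kc(A)_\Q\to\Ks(A).
\end{equation}
Therefore $\Ks$ satisfies descent on smooth affinoids, and $\Ks_0(A)=K_0(A)_\Q$.

We extend $\Kc$ and $\Ks$ to sheaves on all smooth rigid spaces $Y$. There are natural maps
\[
\Kc(Y)\to\Ks(Y)\xrightarrow{\ch}\bigoplus_rR\Gamma(Y,\Omega^\bullet_Y)[2r].
\]
On the class of an idempotent matrix $e$, the $r$-th component is $\pm\frac1{r!}\mathrm{tr}(e(de)^{2r})$, with a sign depending only on $r$ \cite[\S8.3]{Lod}. We normalize these signs to get the usual Chern character.

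\subsection{Homotopy invariance}
Part (2) below is due to \cite{KST} when $A$ has a regular model, and appears in general in the recent preprint \cite{A1}. We include a proof for completeness. It uses the classical idea that Noether differents annihilate the singularity category (cf.\ \cite{IT}).

\begin{proposition}\label{homotopy}
For a smooth affinoid algebra $A$, the following maps are equivalences:
\begin{enumerate}
\item $\Ks(A)\to\Ks(A\langle u\rangle)$;
\item $\Kc(A)\to\varprojlim_n\Kc(A\langle p^nu\rangle)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $A$ is a domain. Put $R=A^\circ$, and let $NK(-)$ be the cofibre of $K(-)\to K(-[u])$. By Lemma \ref{lattice} we may compute with $R[u]$. Note that $NK(A)=0$. Part (1) follows because $NK(R')_\Q=NK(R'_\Q)$ for every ring $R'$ \cite{Wei}.

The transition maps in (2) are induced by $\psi\colon u\mapsto pu$. Clearly $\psi^m$ is zero on $NK(R/p^m)$. Exchanging limits, it remains to show that some power of $\psi$ is zero on $NK(R)$.

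Let $\cC$ be the idempotent completion of $D^b(R)/\Perf(R)$. Every finitely generated $R[u]$-module has a two-term resolution by extended modules, so $D^b(R)[u]=D^b(R[u])$. Hence $NK(D^b(R))=0$ by \cite{Qui,Sch}, and $NK(R)=NK(\cC)[-1]$. An exact functor on $\cC[u]$ is the same as an exact functor on $\cC$ together with an endomorphism. So if $p^N$ is null as an endomorphism of $\mathrm{id}_\cC$, then $\psi^N$ is equivalent to the functor $u\mapsto0$ on $\cC[u]$, and is zero on $NK(\cC)$.

It therefore suffices to show that the kernel of $R\to\pi_0\mathrm{End}(\mathrm{id}_\cC)$ lies in no maximal ideal $\mathfrak m$ of $A$. Choose a Noether normalization $P=\cO_k\langle x_1,\dots,x_e\rangle\to R$. Changing the images of the $x_i$ by elements of $\varpi R$ preserves finiteness, so we can arrange that the $dx_i$ generate $\Omega^1_{A/k}$ at $\mathfrak m$. Then $R[1/a]$ is \'etale over $P$ for some $a\in R\setminus\mathfrak m$.

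Put $R^e=R\otimes_P^LR$. The multiplication $R^e\to R$ has an $R^e$-linear section after inverting $a\otimes1$. Since $R^e$ is bounded and $R$ is almost perfect over it, some power $a^n\colon R\to R$ factors $R^e$-linearly through $R^e$. Thus $a^n\colon M\to M$ factors through $R\otimes^L_PM$, naturally in $M\in D^b(R)$. This complex is perfect because $P$ is regular. So $a^n$ lies in the kernel.
\end{proof}

\subsection{Charts}
Using formal models of the $\cO(D_i)$, fix a finite affinoid cover of $X$ and local equations $f_i$ of the $D_i$ whose ratios on overlaps have absolute value $1$. An affinoid open is \emph{small} if it lies in a member of this cover. The quasi-compact opens
\[
U_n=\{|f_i|\geq|p|^n\text{ for all }i\}
\]
exhaust $U$.

A \emph{chart} is a small affinoid $V\cong S\times\DD^m$, with $S$ a smooth affinoid, which meets exactly $m$ of the $D_i$ and has the corresponding functions $t_i=p^{-c}f_i$ as coordinates on $\DD^m$, for some $c$. Charts form a basis of $X$ by Kiehl's tubular neighbourhood theorem \cite[Theorem 1.18]{Kie}.

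\begin{lemma}\label{local}
Let $(\mathcal F_n)_{n\geq0}$ be sheaves of spectra on $X$. Suppose that for each chart $V$ we have $\mathcal F_n(V)=0$ for $n\gg0$. Then $\mathcal F_n(X)=0$ for $n\gg0$.
\end{lemma}

\begin{proof}
Choose a hypercover $V_\bullet$ of $X$ by finite disjoint unions of charts. Let $T$ be the realization, in sheaves of spaces, of its semi-simplicial $d$-skeleton. Then $T$ is $d$-connective. A spectral space of Krull dimension $d$ has homotopy dimension at most $d$ \cite[Theorem 3.12]{CM}, so $T$ has a global section. Hence $\mathcal F_n(X)$ is a retract of $\mathcal F_n(T)$. The latter is a finite limit of the $\mathcal F_n(V_j)$ with $j\leq d$.
\end{proof}

\section{The logarithmic $K$-theory sheaves}\label{s3}

\subsection{Three orders}
Let $f$ be a central non-zero-divisor in a ring $B$. Consider the subrings
\[
\Lambda_0=\begin{pmatrix}B&B\\B&B\end{pmatrix}\supset
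\Lambda_*=\begin{pmatrix}B&B\\fB&B\end{pmatrix}\subset
\Lambda_1=\begin{pmatrix}B&f^{-1}B\\fB&B\end{pmatrix}
\]
of $M_2(B[1/f])$. They form a diagram indexed by $\Sigma=\{0\leftarrow *\to1\}$. For a localizing invariant $E$ put
\[
E_{\log}(B,f)=\colim_{\sigma\in\Sigma}E(\Lambda_\sigma).
\]
The upper left corner gives compatible maps $E(B)\to E(\Lambda_\sigma)$. They are Morita equivalences for $\sigma=0,1$, and for all $\sigma$ if $f$ is a unit.

\begin{lemma}\label{orders}
\leavevmode
\begin{enumerate}
\item The lower right entry modulo $f$ gives a fibre sequence $E(B)\to E(\Lambda_*)\to E(B/f)$.
\item There is a natural fibre sequence $E(B/f)\xrightarrow{i_*}E(B)\to E_{\log}(B,f)$, where $i_*$ is the transfer.
\item The map $E(B)\to E_{\log}(B[t],t)\times_{E(B[t^{\pm1}])}E(B[t^{-1}])$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_1,P_2$ be the rows of $\Lambda_*$, as right modules. Let $M$ be the cokernel of the injection $fe_{21}\colon P_1\to P_2$. Then $P_1$ and $M$ generate $\Perf(\Lambda_*)$, and
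\[
R\mathrm{End}(P_1)=B,\qquad R\mathrm{Hom}(P_1,M)=0,\qquad R\mathrm{End}(M)=B/f.
\]
Hence $E(\Lambda_*)=E(B)\oplus E(B/f)$. Base change to $B/f$ kills $P_1$ and sends $M$ to $B/f$, which gives (1).

Base change to $\Lambda_0$ sends $M$ to the module Morita equivalent to $B/f$. Base change to $\Lambda_1$ kills $M$, because $f^{-1}e_{12}\in\Lambda_1$. So $E_{\log}(B,f)$ is the pushout of the two maps $(1,i_*)$ and $(1,0)$ from $E(B)\oplus E(B/f)$ to $E(B)$. This gives (2).

By (2) and Zariski descent, the target in (3) is the cofibre of the transfer $E(B)\to E(\mathbb P^1_B)$ along $t=0$. This transfer is multiplication by $[\cO]-[\cO(-1)]$. So (3) follows from the projective bundle formula.
\end{proof}

\subsection{Purity}
For a small affinoid $V$ and $\sigma\in\Sigma^I$, let $\Lambda_\sigma(V)$ be the tensor product over $\cO(V)$ of the rings $\Lambda_{\sigma_i}$ attached to $(\cO(V),f_i)$. It is a finite free $\cO(V)$-algebra, hence a Banach algebra. It does not depend on the equations $f_i$.

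\begin{definition}
For $F\in\{\Kc,\Ks,C\}$ put $F_{\log}(V)=\colim_{\sigma\in\Sigma^I}F(\Lambda_\sigma(V))$.
\end{definition}

If $V\subset U$, the diagram is constant and the corner map identifies $F_{\log}(V)$ with $F(V)$. The goal of this section is the following theorem.

\begin{theorem}\label{purity}
The presheaves $\Kc_{\log}$ and $\Ks_{\log}$ satisfy descent on small affinoids, and so define sheaves on $X$. The restriction maps
\[
\Kc_{\log}(X)\to\Kc(U),\qquad\Ks_{\log}(X)\to\Ks(U)\to\Ks(U_n)\quad(n\gg0)
\]
are equivalences.
\end{theorem}

We first treat charts. For a functor $F$ on Banach algebras put
\[
LF(B)=F_{\log}(B\langle t\rangle,t),\qquad P_nF(B)=F(B\langle t,p^nt^{-1}\rangle),\qquad P_\infty F=\varprojlim_nP_nF.
\]
These operations commute with each other. For our three functors there are compatible restriction maps $LF\to P_nF$. Apply Lemma \ref{orders} to $R[t]$, for $R$ a lattice in $B$. This gives, naturally in $B$, a fibre sequence and an equivalence
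\begin{gather}
F(B)\to F(B\langle t\rangle)\to LF(B),\label{gysin}\\
F(B)\xrightarrow{\ \sim\ }LF(B)\times_{P_0F(B)}F(B\langle t^{-1}\rangle).\label{line}
\end{gather}

\begin{lemma}\label{chart}
Let $(F,n)$ be $(\Kc,\infty)$, or $(\Ks,n)$ with $0\leq n<\infty$. Then $L^mF(A)\to P_n^mF(A)$ is an equivalence for every smooth affinoid algebra $A$ and every $m\geq0$.
\end{lemma}

\begin{proof}
Let $m=1$. For finite $j$, the disc $\{|t^{-1}|\leq|p|^{-j}\}$ is covered by an annulus and the disc $\{|t^{-1}|\leq1\}$. Descent gives
\[
F(A\langle p^jt^{-1}\rangle)=P_jF(A)\times_{P_0F(A)}F(A\langle t^{-1}\rangle).
\]
Comparing with \eqref{line}, we see that $LF(A)\to P_jF(A)$ has the same cofibre as $F(A)\to F(A\langle p^jt^{-1}\rangle)$, compatibly in $j$. Now apply Proposition \ref{homotopy}.

In general, factor the map as
\[
L(L^{m-1}F)\to L(P_n^{m-1}F)=P_n^{m-1}(LF)\to P_n^{m-1}(P_nF).
\]
By \eqref{gysin}, the first arrow at $A$ is the cofibre of the values of $L^{m-1}F\to P_n^{m-1}F$ at $A$ and at $A\langle t\rangle$. It is an equivalence by induction. The second arrow is an equivalence by the case $m=1$.
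\end{proof}

\begin{proof}[Proof of Theorem \ref{purity}]
Let $F$ be $\Kc$ or $\Ks$. We show that $V\mapsto F(\Lambda_\sigma(V))$ satisfies descent, by induction on $|I|$. The case $I=\varnothing$ was done in Section \ref{s2}. Pick $i\in I$, and let $B(V)$ be the tensor product of the factors other than the $i$-th. If $\sigma_i\ne *$, then $F(\Lambda_\sigma(V))=F(B(V))$. If $\sigma_i=*$, there is a natural fibre sequence
\[
F(B(V))\to F(\Lambda_\sigma(V))\to F(B(V)/f_i).
\]
To see this, scale $f_i$ into a lattice $R\subset B(V)$ which is finite over $\cO(V)^\circ$. Then $R/f_i$ has bounded $p$-power torsion, so Lemmas \ref{orders}(1) and \ref{lattice} apply. The outer terms are of the same kind, on $X$ and on $D_i$, with one component fewer. So they satisfy descent. Hence so does the finite colimit $F_{\log}$.

For a chart $V=S\times\DD^m$ with $A=\cO(S)$, and for $n\gg0$, we have
\[
F_{\log}(V)=L^mF(A),\quad F(V\cap U)=P_\infty^mF(A),\quad F(V\cap U_n)=P^m_{n-c}F(A).
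\]
Consider the cofibres of $\Kc_{\log}(V)\to\Kc(V\cap U)$ and of $\Ks_{\log}(V)\to\Ks(V\cap U_n)$, as sheaves in $V$. By Lemmas \ref{chart} and \ref{local} they vanish on $X$, the latter for $n\gg0$. Finally $\Ks(U)=\varprojlim\Ks(U_n)$.
\end{proof}

\section{Comparisons}\label{s4}

\subsection{The logarithmic Chern character}
Elements of $\Lambda_\sigma(V)$ are matrices of functions on $V$ with poles along $D$. Define
\[
\varepsilon(a_0\otimes\dots\otimes a_n)=\tfrac1{n!}\,\mathrm{tr}(a_0\,da_1\wedge\dots\wedge da_n).
\]
This is the generalized trace \cite[\S1.2]{Lod} followed by the map \eqref{hkr}. So it is a map of mixed complexes, strictly compatible with change of $\sigma$ and $V$.

Its values have logarithmic poles. Indeed, there is a diagonal matrix $g$ of monomials in the $f_i$ such that each $a\in\Lambda_\sigma(V)$ is $ga'g^{-1}$ with $a'$ holomorphic. Then
\[
da=g\bigl(da'+[g^{-1}dg,a']\bigr)g^{-1},
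\]
and $g^{-1}dg$ is logarithmic. By continuity we obtain
\[
\varepsilon\colon C_{\log}(V)\to\bigl(\Omega^*_X(\log D)(V),0,d\bigr).
\]
For $V\subset U$ this is \eqref{hkr}.

\begin{proposition}\label{loghkr}
If $V$ is a chart, then $\varepsilon$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Let $V_0\subset V$ be the locus where all $|t_i|=1$. By \eqref{line} we have $P_0C=LC\oplus NC$, where $NC(B)$ is the fibre of the map $C(B\langle t^{-1}\rangle)\to C(B)$ given by $t^{-1}\mapsto0$. Apply this in each of the $m$ variables, and use \eqref{hkr}. We find that $H_*C_{\log}(V)$ injects into $\Omega^*(V_0)$, and that
\[
\Omega^*(V_0)=H_*C_{\log}(V)+\textstyle\sum_iN_i.
\]
Here $N_i$ consists of the forms which involve only negative powers of $t_i$, when written in terms of the $dt_j/t_j$ and forms on $S$.

The injection factors through $\varepsilon$ and the inclusion $\Omega^*_X(\log D)(V)\subset\Omega^*(V_0)$. This subspace consists of the forms with no negative powers, so it meets $\sum N_i$ trivially. Hence $\varepsilon$ is bijective on homology.
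\end{proof}

\begin{theorem}\label{square}
There is a cartesian square as in Theorem \ref{comparison}. Its right arrow is the map $\ch$ of Section \ref{s2}.
\end{theorem}

\begin{proof}
Apply Proposition \ref{beilinson} to $\Lambda_\sigma(V)$, take the colimit over $\sigma$, and compose with $\varepsilon$. This gives a commutative square of sheaves on $X$,
\[
\begin{tikzcd}
(\Kc_{\log})_\Q\ar[r]\ar[d]&\Ks_{\log}\ar[d]\\
\bigoplus_r\Omega_X^{\geq r}(\log D)[2r]\ar[r]&\bigoplus_r\Omega_X^\bullet(\log D)[2r].
\end{tikzcd}
\]
The map between the horizontal fibres is the map induced by $\varepsilon$ on cyclic homology, shifted by one. It is an equivalence on charts by Proposition \ref{loghkr}, and hence on $X$ by Lemma \ref{local}. Since $X$ is quasi-compact and separated, global sections commute with rationalization. Theorem \ref{purity} then identifies the top row with $\Kc(U)_\Q\to\Ks(U)$. Over $U$ the right arrow is $\ch$ by construction.
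\end{proof}

\subsection{Good reduction}

\begin{proposition}\label{good}
If $U$ is affine with good reduction, then
\[
\Ks_j(U)\cong K_j(U_\kappa)_\Q\oplus K_{j-1}(U_\kappa)_\Q.
\]
On $\Ks_0(U)=K_0(U_\kappa)_\Q$, the map $\ch$ is the Chern character in rigid cohomology.
\end{proposition}

\begin{proof}
Take for $f_i$ local equations of the components of $\mathcal D$. Let $\mathrm{Spf}\,R$ be a small affine open of the completion of $\cX$, with generic fibre $V$. The orders built from $R$ are lattices in the $\Lambda_\sigma(V)$. So $\Ks_{\log}(V)$ is the rationalized pushout of
\[
K_{\log}(R[1/p])\leftarrow K_{\log}(R)\to K_{\log}(R/\varpi),
\]
where $K_{\log}$ is formed with respect to all the $f_i$. In each of these three regular rings $R'$, the $f_i$ define a strict normal crossing divisor. Lemma \ref{orders}(2), Quillen's localization theorem and induction on $|I|$ give $K_{\log}(R')=K(R'[1/\prod f_i])$. Thus $\Ks_{\log}(V)=\Ks(V\cap U_0)$. By descent and Theorem \ref{purity}, $\Ks(U)=\Ks(U_0)$.

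The affinoid $U_0$ is the generic fibre of the completion of $\mathcal U$. By d\'evissage, $\Ks(U_0)$ is the cofibre of the endomorphism $i^*i_*$ of $K(U_\kappa)_\Q$, where $i$ is the inclusion of the special fibre. This endomorphism is zero because the conormal bundle is trivial. The first assertion follows.

Let $P$ be the weak completion of $\cO(\mathcal U)$. It is regular and henselian along $\varpi$. So $K_0(P)=K_0(U_\kappa)$, and $K_0(P)=K_0(P[1/p])$ since again $i^*i_*=0$. Now $P[1/p]$ is the colimit of $\cO(W)$ over the affinoid strict neighbourhoods $W$ of $U_0$. Hence our isomorphism in degree $0$ is the restriction map
\[
\Ks_0(U)\to\colim_WK_0(W)_\Q=K_0(P[1/p])_\Q.
\]
This map commutes with $\ch$. The de Rham Chern character of $P[1/p]$ is the rigid Chern character of $U_\kappa$.
\end{proof}

\section{Analytic cycles}\label{s5}

\subsection{Vector bundles on Stein spaces}
By descent, a vector bundle on a smooth rigid space $Y$ has a class in $\Kc_0(Y)$. Let $S=\bigcup S_n$ be smooth, connected and Stein of dimension $d$, and put $A_n=\cO(S_n)$. Proposition \ref{known} gives an exact sequence
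\begin{equation}\label{milnor}
0\to{\varprojlim}^1K_1(A_n)\to\Kc_0(S)\to\varprojlim K_0(A_n)\to0.
\end{equation}
Suppose that $G$ is glued from trivial bundles of rank $e$ on the $S_n$ by matrices $g_n\in\GL_e(A_n)$. Then $[G]-e$ is the class of $(g_n)$ in ${\varprojlim}^1K_1(A_n)$, by naturality of the Milnor sequence for $B\GL_e(A_n)\to\Omega^\infty\Kc(A_n)$.

We use the stability theorems of Serre, Bass and Vaserstein \cite{Bas,Vas}. For $e\geq d+2$, a class of rank $e$ in $K_0(A_n)$ is represented by a projective module, unique up to isomorphism. Moreover $\GL_e(A_n)\to K_1(A_n)$ is onto, and its kernel is the elementary subgroup. We combine these with the usual Runge approximation argument.

\begin{lemma}\label{stein}
\leavevmode
\begin{enumerate}
\item Every class in $\Kc_0(S)$ is of the form $[E]-m$, for a vector bundle $E$ and an integer $m$.
\item Two bundles with the same class in $\Kc_0(S)$ are stably isomorphic. In particular $K_0(S)=\Kc_0(S)$, and every bundle is a summand of a trivial one.
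\item For $e\geq d+2$, the map $\GL_e(\cO(S))\to\varprojlim K_1(A_n)$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Add an integer to the given class $x$ so that its rank is at least $d+2$. The modules representing the $x|_{S_n}$ restrict to one another, so they glue to a bundle $E'$. Then $x-[E']$ lies in the left term of \eqref{milnor}, so it equals $[G]-e$ for some $G$ as above. Take $E=E'\oplus G$.

(2) By (1) we can add a common bundle so that both classes become an integer $e\geq d+2$. It then suffices to show that a bundle $E$ of class $e$ is trivial. Each $E|_{S_n}$ has a basis $b_n$; write $b_{n+1}=b_ng_n$ on $S_n$. The class of $(g_n)$ vanishes, so after changing the bases every $g_n$ is a product of elementary matrices. Such a product can be approximated by one defined over $A_{n+1}$. Modifying $b_1,b_2,\dots$ in turn by such products, we arrange that $g_n\equiv1$ modulo $p^{n+1}A_n^\circ$. Then the $b_n$ converge to a basis of $E$.

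(3) Represent a compatible system by matrices $g_n$. Then $g_n^{-1}g_{n+1}$ is a product of elementary matrices over $A_n$. As in (2), we can make it congruent to $1$ modulo $p^{n+1}A_n^\circ$. The $g_n$ then converge to some $g\in\GL_e(\cO(S))$. Each $g_n^{-1}g$ has determinant $1$ and is congruent to $1$ modulo $pA_n^\circ$. So it is trivial in $K_1(A_n)$, by Gaussian elimination.
\end{proof}

\begin{lemma}\label{inject}
If $U$ is Stein, then $H^*_{\dR}(U)\to H^*_{\dR}(W)$ is injective for some affinoid open $W\subset U$. Hence $H^*_{\dR}(U)=\varprojlim_WH^*_{\dR}(W)$.
\end{lemma}

\begin{proof}
By \cite{KieB}, the complex of Fr\'echet spaces $\Omega^\bullet(U)$ computes $H^*_{\dR}(U)$, and it is dense in each $\Omega^\bullet(S_n)$. Its cohomology is finite-dimensional, so the exact forms are a closed subspace. A form which is exact on every $S_n$ is a limit of exact forms, hence exact. The kernels of the restrictions to the $S_n$ thus decrease to zero, and one of them vanishes. Surjectivity onto the limit is part of the Milnor sequence.
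\end{proof}

So we can define the \emph{class} of a closed analytic subspace $Z\subset U$ of pure codimension $r$. It is the element of $H^{2r}_{\dR}(U)$ which restricts to $\ch_r(\cO_Z|_W)$ on each affinoid $W$.

\begin{lemma}\label{bertini}
Let $U$ be Stein and let $E$ be a vector bundle of rank $e\geq r$. Then $c_r(E)$ is the class of a closed analytic subspace of pure codimension $r$, possibly empty.
\end{lemma}

\begin{proof}
By Lemma \ref{stein}(2), a finite-dimensional space $\Gamma$ of sections generates $E$. Put $m=e-r+1$. Let $T\subset U\times\Gamma^m$ be the locus where the $m$ sections are dependent; it has codimension $r$. It has countably many irreducible components, and $k$ is uncountable. So we can set the first coordinate of $\Gamma^m$ equal to a constant in $k$ in such a way that the dimension of every component drops. Repeating this with the other coordinates, we get $m$ sections whose degeneracy locus $Z$ has codimension at least $r$.

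Being determinantal, $Z$ has pure codimension $r$, and the Eagon--Northcott complex resolves $\cO_Z$. The Thom--Porteous formula gives $\ch_r(\cO_Z)=c_r(E)$ on every affinoid.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{comparison}]
The square is Theorem \ref{square}, and the last assertion is Proposition \ref{good}. The horizontal fibres of the square are $\bigoplus_rR\Gamma(X,\Omega^{<r}_X(\log D))[2r-1]$. The logarithmic Hodge--de Rham spectral sequence degenerates \cite[Theorem 1.3]{LP}, so
\[
H^j(X,\Omega_X^{<r}(\log D))=H^j_{\dR}(U)/\Fil^r.
\]
Take homotopy groups and apply Lemma \ref{stein}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1)$\Rightarrow$(2). The classes $[\cO_Z|_{S_n}]$ form an element of $\varprojlim K_0(A_n)$. By \eqref{milnor} and Lemma \ref{stein}(1), it is the image of some $[E]-m$.

(2)$\Rightarrow$(3). Condition (a) follows from Theorem \ref{comparison}, and (b) is clear.

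(3)$\Rightarrow$(1). We first show that (b) alone implies
\begin{equation}\label{special}
\alpha=\ch(\xi)\quad\text{for some }\xi\in\Ks_0(U).
\end{equation}
By Theorem \ref{purity} and Lemma \ref{inject}, choose $n$ such that $\Ks(U)=\Ks(U_n)$ and $H^*_{\dR}(U)\to H^*_{\dR}(U_n)$ is injective. Choose an affinoid $V\supset U_n$ and $y\in K_0(V)_\Q$ with $\ch_r(y)=\alpha|_V$. The Adams operation $\psi^2$ multiplies $\ch_s$ by $2^s$. After applying a polynomial in $\psi^2$ to $y$, we may therefore assume that $\ch_s(y)=0$ for $s\neq r$. Let $\xi\in\Ks_0(U)$ be the class which agrees with $y$ on $U_n$. Then $\ch(\xi)-\alpha$ vanishes on $U_n$, hence on $U$. This proves \eqref{special}.

By (a) and Theorem \ref{comparison}, $\xi$ lifts to $K_0(U)_\Q$. So there are an integer $N>0$ and a bundle $E$ of rank $e\geq r$ with $\ch(E)=e+(-1)^{r-1}N\alpha$. Newton's identities give $c_r(E)=(r-1)!\,N\alpha$. Now Lemma \ref{bertini} gives (1).

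Finally, \eqref{special} also implies (b), because $\Ks_0(V)=K_0(V)_\Q$ for affinoid $V$. In the case of good reduction, Proposition \ref{good} and the Riemann--Roch theorem show that \eqref{special} holds exactly when $\alpha$ comes from $\mathrm{CH}^r(U_\kappa)_\Q$.
\end{proof}

For $\cX\subset\mathbb P^n$ smooth and projective over $\cO_k$, let $\mathcal J$ be the complement of the incidence divisor in $\cX\times(\mathbb P^n)^\vee$. This is Jouanolou's device. Its generic fibre $J$ is affine with good reduction. Since $\mathcal J\to\cX$ is a bundle of affine spaces, it induces isomorphisms on filtered de Rham cohomology and on the Chow groups of both fibres.

\begin{proof}[Proof of Theorem \ref{codim2}]
The class $\xi$ defines an element of $\Ks_0(X)$. Its image under $\ch$ is $\ch^{\mathrm{crys}}(\xi)$, as one sees by pulling back to $J$ and using Proposition \ref{good}. By Theorem \ref{square} with $D=\varnothing$, there are $N>0$ and $x\in\Kc_0(X)$ with $\ch(x)=N\ch^{\mathrm{crys}}(\xi)$. (This lifting is also given by \cite[Theorem D]{AMMN}.)

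Write $Y=Y_1\cup Y_2$ with $Y_i$ affine; then $Y_{12}=Y_1\cap Y_2$ is affine too. By Lemma \ref{stein}, for $m\gg0$ there are bundles $E_i$ on $Y_i$ of class $x|_{Y_i}+m$ which are isomorphic on $Y_{12}$. Glue them to a bundle $E'$ on $Y$. By the Mayer--Vietoris sequence,
\[
x|_Y+m-[E']=\partial(z)\quad\text{for some }z\in\Kc_1(Y_{12}).
\]
By Lemma \ref{stein}(3) there is $g\in\GL_e(\cO(Y_{12}))$ whose class agrees with $z$ on every affinoid. Then $\ch(g)=\ch(z)$, by Lemma \ref{inject} for $Y_{12}$. Gluing trivial bundles along $g$ gives a bundle $G$ on $Y$ of class $e+\partial[g]$. As $\ch$ is a map of sheaves of spectra, it commutes with $\partial$. So $E=E'\oplus G$ satisfies $\ch(E)=\ch(x)|_Y+m+e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonalg}]
We use Griffiths' transversality argument; compare \cite[Appendix B]{BEK0}. The summand $r=2$ in the second term of the sequence of Theorem \ref{comparison} surjects onto $H^3(X,\cO_X)$. Let $Q$ be the quotient of $H^3(X,\cO_X)$ by the image of $\Ks_1(U)$. Since $\kappa$ is finite, $\Ks_1(U)$ is countable by Proposition \ref{good}. So $Q$ is uncountable, and we have a surjection
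\[
a\colon\ker\bigl(K_0(U)_\Q\to\Ks_0(U)\bigr)\to Q.
\]

Let $\mathcal E$ be a vector bundle on $X\times\DD^m$, and let $s,s'\in\DD^m(k)$. By Proposition \ref{homotopy}(1), the difference between $\mathcal E$ and the pullback of $\mathcal E_s$ vanishes in $\Ks_0(X\times\DD^m)$. By \eqref{fibre}, it comes from a class $\eta\in\bigoplus_rH^{2r-1}(X\times\DD^m,\Omega^{<r})$. Then $[\mathcal E_{s'}]-[\mathcal E_s]$ comes from $\eta(s')-\eta(s)$. The image of $\eta$ in $H^3(X,\cO_X)\otimes\cO(\DD^m)$ lifts to the hypercohomology of $\cO\to\Omega^1$. So its derivative along $\DD^m$ is zero, and it is constant. Thus $([\mathcal E_{s'}]-[\mathcal E_s])|_U$ lies in the kernel of $a$.

Stratifying Quot schemes, we parametrize all vector bundles on $X$ by the $k$-points of countably many smooth varieties. These points are covered by countably many polydiscs. Hence $K_0(X)_\Q$ is countable modulo the span of the differences above, and the classes in the domain of $a$ which come from $X$ have countable image in $Q$. So $K_0(X)_\Q\to K_0(U)_\Q$ is not onto. By GAGA, a bundle whose class is not in the image has no coherent extension to $X$.
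\end{proof}

\begin{remark}
Consider a smooth projective family over a smooth $\cO_k$-scheme, and a horizontal section $\alpha$ of $\Fil^rH^{2r}_{\dR}$ over the generic fibre of the base. Suppose that $\alpha$ is algebraic at one $\cO_k$-point $s$. On the residue disc of $s$, parallel transport is the crystalline identification \cite{BO}. So at every $k$-point of that disc, a multiple of $\alpha$ is the class of an analytic subspace on each affine open of the fibre, and comes from a vector bundle outside codimension two. This is an analytic form of Grothendieck's variational Hodge conjecture.
\end{remark}

\begin{remark}\label{left}
By Theorem \ref{main} for $J$, the classes which Conjecture \ref{FM} predicts to be algebraic are exactly the rational multiples of classes of analytic subspaces of $J$. Hence the conjecture for $\cX$ is equivalent to the statement that every closed analytic subspace of $J$ of pure codimension is cohomologous to an algebraic cycle with rational coefficients. Corollary \ref{nonalg} shows that the corresponding statement for classes in $K_0$ is false in general.
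\end{remark}

\begin{thebibliography}{BLMP26}
\bibitem[A1]{A1} \emph{On analytic $\mathbb A^1$-invariance of continuous $K$-theory for smooth rigid spaces}, preprint, arXiv:2612.19811.
\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).
\bibitem[BC]{BC} F.~Baldassarri, B.~Chiarellotto, \emph{Algebraic versus rigid cohomology with logarithmic coefficients}, Barsotti Symposium in Algebraic Geometry, 1994.
\bibitem[Bas]{Bas} H.~Bass, \emph{Algebraic $K$-theory}, Benjamin, 1968.
\bibitem[Bei]{Bei} A.~Beilinson, \emph{Relative continuous $K$-theory and cyclic homology}, M\"unster J. Math. 7 (2014).
\bibitem[BO]{BO} P.~Berthelot, A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).
\bibitem[BLMP24]{BLMP1} F.~Binda, T.~Lundemo, A.~Merici, D.~Park, \emph{Logarithmic TC via the infinite root stack and the Beilinson fiber square}, arXiv:2408.15627.
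\bibitem[BLMP26]{BLMP2} F.~Binda, T.~Lundemo, A.~Merici, D.~Park, \emph{On the $p$-adic deformation problem for the $K$-theory of semistable schemes}, arXiv:2601.14146.
\bibitem[BEKa]{BEK} S.~Bloch, H.~Esnault, M.~Kerz, \emph{$p$-adic deformation of algebraic cycle classes}, Invent. Math. 195 (2014).
\bibitem[BEKb]{BEK0} S.~Bloch, H.~Esnault, M.~Kerz, \emph{Deformation of algebraic cycle classes in characteristic zero}, Algebr. Geom. 1 (2014).
\bibitem[CM]{CM} D.~Clausen, A.~Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).
\bibitem[CG]{CG} M.~Cornalba, P.~Griffiths, \emph{Analytic cycles and vector bundles on non-compact algebraic varieties}, Invent. Math. 28 (1975).
\bibitem[Dah]{Dah} C.~Dahlhausen, \emph{Continuous $K$-theory and cohomology of rigid spaces}, arXiv:1910.10437.
\bibitem[DLLZ]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu, X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
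\bibitem[DGM]{DGM} B.~Dundas, T.~Goodwillie, R.~McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.
\bibitem[GH06]{GH06} T.~Geisser, L.~Hesselholt, \emph{On the $K$-theory and topological cyclic homology of smooth schemes over a discrete valuation ring}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem[GH11]{GH11} T.~Geisser, L.~Hesselholt, \emph{On relative and birelative algebraic $K$-theory of rings of finite characteristic}, J. Amer. Math. Soc. 24 (2011).
\bibitem[Gra]{Gra} H.~Grauert, \emph{Analytische Faserungen \"uber holomorph-vollst\"andigen R\"aumen}, Math. Ann. 135 (1958).
\bibitem[HM]{HM} L.~Hesselholt, I.~Madsen, \emph{On the $K$-theory of local fields}, Ann. of Math. 158 (2003).
\bibitem[IT]{IT} S.~Iyengar, R.~Takahashi, \emph{Annihilation of cohomology and strong generation of module categories}, Int. Math. Res. Not. (2016).
\bibitem[KST]{KST} M.~Kerz, S.~Saito, G.~Tamme, \emph{$K$-theory of non-archimedean rings I}, Doc. Math. 24 (2019).
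\bibitem[Kie67a]{Kie} R.~Kiehl, \emph{Die de Rham Kohomologie algebraischer Mannigfaltigkeiten \"uber einem bewerteten K\"orper}, Publ. Math. IH\'ES 33 (1967).
\bibitem[Kie67b]{KieB} R.~Kiehl, \emph{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).
\bibitem[LT]{LT} M.~Land, G.~Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. 190 (2019).
\bibitem[LP]{LP} S.~Li, X.~Pan, \emph{Logarithmic de Rham comparison for open rigid spaces}, arXiv preprint, 2018.
\bibitem[Lod]{Lod} J.-L.~Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.
\bibitem[Mor16]{Mor16} M.~Morrow, \emph{A historical overview of pro cdh descent in algebraic $K$-theory and its relation to rigid analytic varieties}, arXiv:1612.00418.
\bibitem[Mor18]{Mor18} M.~Morrow, \emph{Pro unitality and pro excision in algebraic $K$-theory and cyclic homology}, J. Reine Angew. Math. 736 (2018).
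\bibitem[Qui]{Qui} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, 1973.
\bibitem[Sch]{Sch} M.~Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. 253 (2006).
\bibitem[Vas]{Vas} L.~Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Math. USSR-Sb. 8 (1969).
\bibitem[Wei]{Wei} C.~Weibel, \emph{Mayer--Vietoris sequences and module structures on $NK_*$}, Lecture Notes in Math. 854, 1981.
\end{thebibliography}

\end{document}
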